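\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{problem}{Problem}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\head}[1]{\bigskip\noindent\textbf{#1}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\title{Unconditional Near-Quadratic Lower Bounds for Graph Simulation and Dyck Reachability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tight lower bounds for problems in $\mathsf{P}$ are almost always conditional, and several of the conjectures behind them were refuted in 2026. Gibney, Hoppenworth and Thankachan (SOSA'21) gave reductions from Formula-SAT that follow a formula gate by gate while building two objects, each of which sees only half of the input. We extend this method to circuits with feedback. Such circuits can carry an entire RAM computation, so no conjecture is needed.

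We prove that no deterministic word-RAM algorithm decides graph simulation (the simulation preorder) on inputs of size $n$ in $\cO(n^2/\log^{11}n)$ time. This matches the $\cO(n^2)$ algorithms from 1995 up to logarithmic factors. We also prove that Dyck reachability requires $n^{2-o(1)}$ deterministic time. It follows that two-way nondeterministic pushdown automata are strictly more powerful than deterministic ones, which answers a classical question in automata theory.
\end{abstract}

\section{Introduction and Related Work}

Fine-grained complexity explains the running time of an algorithm by a reduction from a problem that is conjectured to be hard. The explanation lasts only as long as the conjecture. In the autumn of 2026, the 3SUM and APSP hypotheses were refuted \cite{AV26}, as were the Exponential Time Hypothesis and its strong form, SETH, for clauses of bounded width (see \cite{MIT26}). One safeguard is to start from a more general problem. Abboud \textit{et al.}~\cite{AHVW16} and Abboud and Bringmann \cite{AB18} start from the satisfiability of branching programs and of formulas. Gibney, Hoppenworth and Thankachan \cite{GHT21} reduce Formula-SAT to pattern matching on labeled graphs (PMLG) and to subtree isomorphism. They build a pattern from one half of an assignment and a host from the other half. Each gate gets one gadget, and a `universal' gadget absorbs the part of the pattern that an OR gate ignores.

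The time hierarchy theorem offers a route that needs no conjecture. It has given polynomial lower bounds for games with $k$ pebbles \cite{AIK84}, for $k$-consistency \cite{Ber13}, and for intersecting $k$ tree automata \cite{SW15}. These arguments lose a constant factor in the exponent, so they become informative only for large $k$.

In this work we combine the gadget method with the hierarchy argument and lose nothing in the exponent. We treat the following two problems. In both, $n$ is the total number of vertices and edges.

\head{Graph Simulation.}
Let $P$ and $G$ be directed graphs with labeled edges. A relation between their vertices is a \emph{simulation} if, whenever it contains $(u,v)$ and $u\xrightarrow{c}u'$ is an edge of $P$, it contains $(u',v')$ for some edge $v\xrightarrow{c}v'$ of $G$. We write $u\preceq v$ if some simulation contains $(u,v)$. Given $P$, $G$ and vertices $u_0,v_0$, the problem is to decide whether $u_0\preceq v_0$. When $P$ is a path, this is PMLG with a fixed starting vertex.

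Simulation was introduced by Milner \cite{Mil71} and is a basic tool in verification. The algorithms of Henzinger, Henzinger and Kopke \cite{HHK95} and of Bloom and Paige \cite{BP95} decide it in $\cO(n^2)$ time. The problem is $\mathsf{P}$-complete \cite{SJ05}. Groote and Martens \cite{GM24} proved that a strongly subquadratic algorithm would contradict SETH.

\head{Dyck Reachability.}
Let $G$ be a directed graph whose edges are labeled with opening and closing brackets of two types. A walk is \emph{balanced} if it spells a well-bracketed word. Given $G$ and vertices $u_0,v_0$, the problem is to decide whether a balanced walk leads from $u_0$ to $v_0$.

This is the core case of context-free reachability, the problem behind the `cubic bottleneck' of program analysis \cite{HM97,Rep98}. It can be solved in $\cO(n^3/\log n)$ time \cite{Cha08}. The superlinear lower bounds known to us are all conditional \cite{HM97,CCP18,BGKL24}.

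The problem is closely tied to two-way nondeterministic pushdown automata (2NPDAs) \cite{HM97,CMS22}. These machines and their deterministic counterparts (2DPDAs) date from the 1960s \cite{GHI67,AHU68}. Whether the two recognize the same languages is an old question (see \cite{Gal77}) which, to our knowledge, has remained open.

\head{Road Map.}
We first define an intermediate problem, Circuit-Pair, and then state our results. Section~\ref{sec:ram} reduces RAM computation to Circuit-Pair. Sections~\ref{sec:sim} and~\ref{sec:dyck} reduce Circuit-Pair to Graph Simulation and to Dyck Reachability. Section~\ref{sec:disc} discusses what the reductions share and what they leave open.

\subsection{Circuit-Pair}

The reductions in \cite{AB18,GHT21} pass through Formula-Pair, in which one formula is evaluated separately on every pair in $A\times B$. We allow the evaluation at one pair to consult other pairs, and we allow cycles.

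\head{Pair Circuits.}
A \emph{pair circuit} consists of sets $A,B$ of size $N$ and a set $\Gamma$ of gates. Each gate $g$ has one of the types below, and each type comes with a rule for deriving triples $(g,a,b)\in\Gamma\times A\times B$.
\begin{itemize}
\item An \emph{input gate} has a table $\alpha:A\to\{0,1\}$ or a table $\beta:B\to\{0,1\}$. We derive $(g,a,b)$ if $\alpha(a)=1$, respectively if $\beta(b)=1$.
\item An \emph{AND gate} $g=g_1\land g_2$ derives $(g,a,b)$ from both $(g_1,a,b)$ and $(g_2,a,b)$. An \emph{OR gate} $g=g_1\lor g_2$ derives it from either one.
\item A \emph{link gate} has a gate $g_1$ and tables $\sigma:A\to A$ and $\tau:B\to B$. It derives $(g,a,b)$ from $(g_1,\sigma(a),\tau(b))$.
\end{itemize}
Here $g_1$ and $g_2$ may be any gates of $\Gamma$. A triple is \emph{true} if it has a finite derivation.

\begin{problem}[Circuit-Pair]
Given a pair circuit and a triple $(g^*,a^*,b^*)$, is the triple true?
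\end{problem}

An instance has size $\cO(N|\Gamma|)$, but it describes $N^2|\Gamma|$ gate values.

\subsection{Our Results}

\noindent\textbf{The Machine Model.}
A word RAM has a finite program, a constant number of $w$-bit registers, and $2^w$ memory cells of $w$ bits. The input occupies the first cells and the other cells start at zero. The instructions are loads, stores, jumps, comparisons, bitwise operations, shifts, addition, subtraction, multiplication and division. The word operations all have Boolean circuits of size $\cO(w^2)$. On inputs of size $n$, an algorithm uses $w=\kappa\lceil\log n\rceil$ for an integer constant $\kappa$ of its choice. Logarithms are in base two.

A \emph{bounded run} consists of a program $\Pi$, an integer $m$, a word size $w$ with $m\le w=\cO(m)$, and an input of at most $2^m$ words. It is \emph{accepting} if $\Pi$ accepts the input within $4^m$ steps. Hidden constants may depend on $\Pi$ and on the bound for $w/m$. Each reduction below is a single deterministic algorithm that receives $\Pi$ as part of its input. Words of $3m$ bits suffice for it once $m$ is large.

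\begin{thm}\label{thm:sim}
A bounded run can be reduced in $2^m m^{\cO(1)}$ time to an instance of Graph Simulation of size $\cO(2^m m^5)$, such that $u_0\preceq v_0$ if and only if the run is not accepting. The labels are binary and all out-degrees are at most two.
\end{thm}

\begin{thm}\label{thm:dyck}
There is an absolute constant $K$ such that, for large $m$, a bounded run can be reduced in $2^{m+K\sqrt m}$ time to an instance of Dyck Reachability of size at most $2^{m+K\sqrt m}$. A balanced walk from $u_0$ to $v_0$ exists if and only if the run is accepting.
\end{thm}

In both theorems the instance is about as large as the square root of the running time it encodes. The diagonal argument for RAMs \cite{CR73} now gives our main result.

\begin{thm}\label{thm:main}
No deterministic algorithm solves Graph Simulation in $\cO(n^2/\log^{11}n)$ time. There is a constant $C$ such that no deterministic algorithm solves Dyck Reachability in $\cO(n^2/2^{C\sqrt{\log n}})$ time.
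\end{thm}

\begin{proof}
Let $C=2K+1$, and suppose that $\mathcal A$ is such an algorithm for either problem, with word size $\kappa\lceil\log n\rceil$. On the instances of Theorem~\ref{thm:sim} it takes $\cO(4^m m^{10}/m^{11})$ time. On those of Theorem~\ref{thm:dyck} it takes $\cO(4^m/2^{\sqrt m})$ time. Both bounds are $o(4^m)$.

Define a program $D$ that takes an input $(\Pi,m)$ and is run with word size $w=(4\kappa+4)m$. It applies the reduction to the bounded run with program $\Pi$, parameter $m$, word size $w$ and input $(\Pi,m)$. It then calls $\mathcal A$, and accepts if and only if the answer says that this run is not accepting.

For large $m$ the instance has $n\le 4^m$, so $\mathcal A$ expects words of at most $2\kappa m$ bits. The program $D$ gives $\mathcal A$ the unused upper half of its memory and truncates results to the expected length. This costs a constant factor.

Now take $\Pi=D$ and $m$ large. Then $D$ halts on $(D,m)$ in fewer than $4^m$ steps. It therefore accepts if and only if it does not accept, a contradiction.
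\end{proof}

The proofs of the following consequences are in Appendix~\ref{app}.

\begin{cor}\label{cor:pda}
Some 2NPDA recognizes a language that has no deterministic $\cO(n^{2-\varepsilon})$ time algorithm for any $\varepsilon>0$. In particular, no 2DPDA recognizes this language.
\end{cor}

The next corollary concerns arc consistency, the standard propagation test in constraint satisfaction. For two given structures of total size $n$ it takes $\cO(n^2)$ time. Berkholz and Verbitsky \cite{BV18} showed that this is optimal among algorithms based on constraint propagation. We remove that restriction at the cost of logarithmic factors.

\begin{cor}\label{cor:ac}
No deterministic algorithm tests arc consistency in $\cO(n^2/\log^{11}n)$ time.
\end{cor}

Theorem~\ref{thm:main} does not cover randomized algorithms. For them we obtain hardness for all of quadratic time.

\begin{cor}\label{cor:rand}
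Let $0<\varepsilon<1$. If Graph Simulation or Dyck Reachability has a randomized $\cO(n^{2-\varepsilon})$ time algorithm, then every decision problem with a deterministic $\cO(n^2)$ time algorithm has a randomized $n^{2-\varepsilon+o(1)}$ time algorithm.
\end{cor}

\section{Reduction from RAM Computation to Circuit-Pair}\label{sec:ram}

\subsection{Technical Overview}

We use the pair $(a,b)$ as the two halves of a time stamp. The difficulty is random access: a step needs data from an earlier step whose identity is not known in advance. We first arrange that every earlier step is consulted at most once. Requests then have distinct destinations and can travel through a fixed network without collisions. The route of a request depends only on earlier requests, so its reply arrives before the next step needs it.

That circuits with cycles simulate a RAM with polylogarithmic overhead is due to Heath, Kolesnikov and Ostrovsky \cite{HKO23} and Heath \cite{Hea23}. The plan of single-use memory and online routing comes from their work, and the routing step is the classical packing argument for butterfly networks \cite{Lei92}. We need a further property: every wire must act on the two halves of an index separately. We therefore give the whole construction.

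\begin{lem}\label{lem:pair}
A bounded run can be reduced in $2^m m^{\cO(1)}$ time to an instance of Circuit-Pair with $N=\cO(2^m m)$ and $|\Gamma|=\cO(m^4)$. The given triple is true if and only if the run is accepting.
\end{lem}

\subsection{Reduction}

Let $\rho=2w+2$, and let $N$ be the least power of two with $N\ge 2^m\rho$. Put $T=N^2/2$ and $\ell=\log(2T)=\cO(m)$. Also put $t^*=(2^m+4^m)\rho$, which is at most $T$ because $\rho\ge4$.

\head{Single-Use Memory.}
We first rewrite the run as a recurrence in which each state looks back at one earlier state.

\begin{lem}\label{lem:rec}
We can compute words $y_0,\dots,y_{N-1}$, a string $s_0$ of $W=\cO(m^2)$ bits, and Boolean circuits $p,\delta$ of size $\cO(m^2)$ with the following property. For $0\le t<T$, define
\[
p_t=p(s_t),\qquad
z_t=\begin{cases}s_{p_t}&\text{if }p_t<T,\\0^W&\text{otherwise,}\end{cases}
\qquad
s_{t+1}=\delta(s_t,z_t,y_{(t+1)\bmod N}).
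\]
Then the $\ell$-bit numbers $p_t$ are distinct, and each satisfies $p_t\le t$ or $p_t=T+t$. The first bit of $s_{t^*}$ is $1$ if and only if the run is accepting.
\end{lem}

\begin{proof}
Start from an all-zero memory and precede the run by $2^m$ loading steps, which copy the input into the first cells. Let $y_b$ be input word number $\lfloor b/\rho\rfloor$, counting from zero, or $0$ if there is no such word. Let a halted program idle. We may assume that every step reads one cell and then writes that cell, possibly with its old content.

View the memory as the leaves of a complete binary tree of depth $w$. The \emph{record} of a leaf is its content. The record of an inner node is a pair of pointers to its children. A pointer is either $0$, which denotes an all-zero subtree, or a time $t>0$, which means that the child's record is stored in $s_t$.

A state contains the time, a step counter, a position within the current step, and the registers and program counter of $\Pi$. It also contains the address being accessed, a pointer to the root, a buffer of $w+1$ records, and a field for one stored record. Its first bit tells whether $\Pi$ has accepted. This is $\cO(m^2)$ bits in total.

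One machine step takes $\rho$ transitions. The first $w+1$ walk from the root to the addressed leaf and copy the records on this path into the buffer. To follow a nonzero pointer, we set $p_t$ to that pointer. To follow the pointer $0$, we set $p_t=T+t$ and receive the zero record.

The other $w+1$ transitions have $p_t=T+t$ and walk back up. The first of them executes the instruction, using the supplied word $y$ in a loading step, and stores the new record of the leaf. Each later one stores the buffered record of the next node up, with its pointer toward the leaf replaced by the current time $t$. This is correct because $s_t$ holds the child's new record. The last transition also sets the root pointer to $t+1$.

A time serves as the pointer of at most one node. Once it is followed, that node receives a new record before the next walk begins. Hence no time is followed twice. The circuits only select and copy fields, update counters, and perform one word operation, so they have size $\cO(m^2)$.
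\end{proof}

\head{Routes.}
Call each $t<T$ a \emph{request} with destination $p_t$. \emph{Positions} are $\ell$-bit numbers. Bit $j$ of a number is the coefficient of $2^j$, and its \emph{$h$-prefix} consists of its $h$ most significant bits.

For $0\le h\le\ell$, let $r_h(t)$ be the number of requests $t'<t$ such that $p_{t'}$ and $p_t$ have the same $h$-prefix. Destinations are distinct, so $r_h(t)<2^{\ell-h}$. Let $\pi_h(t)$ be the $h$-prefix of $p_t$ followed by $r_h(t)$ written with $\ell-h$ bits. Each $\pi_h$ is injective, and
\[
\pi_0(t)=t,\qquad \pi_\ell(t)=p_t.
\]
A request moves from $\pi_h(t)$ to $\pi_{h+1}(t)$ by correcting one bit at a time. For $h<\ell$ and $0\le j\le\ell$, let $\pi_{h,j}(t)$ take its lowest $j$ bits from $\pi_{h+1}(t)$ and its other bits from $\pi_h(t)$. Let $c_h(p)$ be the bit that follows the $h$-prefix of $p$.

\begin{lem}\label{lem:route}
If $t<t'$ and $c_h(p_t)=c_h(p_{t'})$, then $\pi_{h,j}(t)\ne\pi_{h,j}(t')$.
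\end{lem}

\begin{proof}
Suppose the positions are equal. The $h$-prefix of $\pi_{h,j}(t)$ is that of $p_t$, so $p_t$ and $p_{t'}$ have the same $(h+1)$-prefix. Therefore
\[
0<\pi_{h+1}(t')-\pi_{h+1}(t)\le\pi_h(t')-\pi_h(t),
\]
because the two differences count the requests in $[t,t')$ whose destinations have this $(h+1)$-prefix and this $h$-prefix, respectively. Equality of the upper $\ell-j$ bits makes the right-hand difference smaller than $2^j$. Equality of the lower $j$ bits makes the middle difference a multiple of $2^j$. This is impossible.
\end{proof}

\head{Facts.}
A \emph{fact} $R(i;z)$ says that the array $R$ holds the string $z$ at position $i$. The \emph{intended facts} are $S(t;s_t)$ for $0\le t\le T$, together with the following facts for every request $t$ and all $h,j$ in their ranges:
\begin{gather*}
Q_h(\pi_h(t);p_t),\qquad C_h(\pi_h(t);k_0,k_1),\qquad H_{h,c,j}(\pi_{h,j}(t);p_t,\pi_{h+1}(t)),\\
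\bar Q_h(\pi_h(t);z_t),\qquad \bar H_{h,c,j}(\pi_{h,j}(t);z_t).
\end{gather*}
The arrays $Q_h,\bar Q_h$ exist for $h\le\ell$, and the other arrays in this list for $h<\ell$. Here $c=c_h(p_t)$. The number $k_e$ counts the requests $t'\le t$ whose destination begins with the $h$-prefix of $p_t$ followed by the bit $e$. The barred arrays carry replies. By Lemma~\ref{lem:route} and the injectivity of $\pi_h$, \emph{each array has at most one intended fact at each position}.

\head{Rules.}
Facts are derived by the rules below. In these rules $p$ also names the destination stored in a fact, and $i'$ is either $i$ or $i\oplus2^j$, with one rule for each choice.
\begin{enumerate}[label=R\arabic*.]
\item $S(0;s_0)$ needs no premise. For $1\le i\le T$, derive $S(i;\delta(s,z,y_{i\bmod N}))$ from $S(i-1;s)$ and $\bar Q_0(i-1;z)$.
\item For $i<T$, derive $Q_0(i;p(s))$ from $S(i;s)$.
\item Derive $C_h(i;k_0+1-c,k_1+c)$ from $Q_h(i;p)$ and $C_h(i-1;k_0,k_1)$, where $c=c_h(p)$. If the lowest $\ell-h$ bits of $i$ are zero, instead omit the second premise and use $k_0=k_1=0$.
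\item If $c=c_h(p)$, derive $H_{h,c,0}(i;p,v)$ from $Q_h(i;p)$ and $C_h(i;k_0,k_1)$. Here $v$ is the $(h+1)$-prefix of $p$ followed by $k_c-1$.
\item If $i$ and $v$ agree in bit $j$, derive $H_{h,c,j+1}(i;p,v)$ from $H_{h,c,j}(i';p,v)$.
\item Derive $Q_{h+1}(i;p)$ from $H_{h,c,\ell}(i;p,v)$.
\item For $i<T$, derive $\bar Q_\ell(i;s)$ from $Q_\ell(i;p)$ and $S(i;s)$. For $i\ge T$, derive $\bar Q_\ell(i;0^W)$ from $Q_\ell(i;p)$.
\item Derive $\bar H_{h,c,\ell}(i;z)$ from $H_{h,c,\ell}(i;p,v)$ and $\bar Q_{h+1}(i;z)$.
\item If $i'$ and $v$ agree in bit $j$, derive $\bar H_{h,c,j}(i;z)$ from $H_{h,c,j}(i;p,v)$ and $\bar H_{h,c,j+1}(i';z)$.
\item If $c=c_h(p)$, derive $\bar Q_h(i;z)$ from $Q_h(i;p)$ and $\bar H_{h,c,0}(i;z)$.
\end{enumerate}

\begin{lem}\label{lem:facts}
Every rule takes intended premises to an intended conclusion, and every intended fact is derivable.
\end{lem}

\begin{proof}
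For R1 and R2, the first claim is the recurrence together with $\pi_0(t)=t$. In R3--R10, the first premise belongs to a unique request $t$.
\begin{itemize}
\item In R3, the lowest $\ell-h$ bits of $i$ are $r_h(t)$. If they are zero, $t$ is the first request with its $h$-prefix. Otherwise position $i-1$ belongs to the previous such request. In both cases the new counts are correct.
\item In R4, we have $k_c-1=r_{h+1}(t)$, so $v=\pi_{h+1}(t)$.
\item In R5, the condition on bit $j$ forces $i=\pi_{h,j+1}(t)$. Rule R6 uses $\pi_{h,\ell}=\pi_{h+1}$.
\item In R7, we have $i=p_t$, so the reply is $z_t$.
\item In R8--R10, the second premise sits at the next place on the route of $t$. By uniqueness, it carries $z_t$.
\end{itemize}

For the second claim, we use induction on $t$. Suppose that $S(0;s_0),\dots,S(t;s_t)$ and all facts of earlier requests have been derived. Rules R2--R6 carry request $t$ to position $p_t$, and they need only counts from earlier requests. Rule R7 applies because $p_t\le t$ or $p_t\ge T$. Rules R8--R10 bring the reply back, and R1 gives $S(t+1;s_{t+1})$.
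\end{proof}

\subsection{Completing the Reduction}

There are $\cO(m^2)$ arrays and rules. Each rule has a condition and an output string. Both are computed by circuits of size $\cO(m^2)$ from $i$, $y_{i\bmod N}$ and the contents of at most two premises.

Let $A=B=\{0,\dots,N-1\}$, and identify the position $i=aN+b$ with $(a,b)$. Each bit of $i$ or of $y_{i\bmod N}$ depends on $a$ alone or on $b$ alone. These bits, their negations and the constants are therefore input gates. For each array $R$ we introduce \emph{array gates} $R^{\star}$ and $R^{e,c}$. The first is meant to hold at $i$ if $R$ has an intended fact there. The second is meant to hold if, in addition, bit $e$ of its content equals $c$.

A gate can be read at position $i\oplus2^j$ through one link gate, because the flip changes only $a$ or only $b$. To read it at $i-1$, use the links
\[
(a,b)\mapsto(a,b-1)\qquad\text{and}\qquad(a,b)\mapsto(a-1,b-1),
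\]
with arithmetic modulo $N$. Take the AND of the first with the input gate $[b\ne0]$, the AND of the second with $[b=0]$, and the OR of the results.

We remove negations from the circuits of the rules in the usual dual-rail way. Every wire becomes two monotone gates, one for the value $0$ and one for the value $1$. A rule \emph{fires} if the gates $R^\star$ of its premises and the $1$-rail of its condition all hold. This is an AND of at most three gates. We define $R^\star$ as the OR of the firing gates of the rules that conclude a fact about $R$. We define $R^{e,c}$ as the OR, over the same rules, of the AND of the firing gate with the $c$-rail of output bit $e$. In total there are $\cO(m^4)$ gates.

We claim that the array gates are true exactly where they are meant to hold. By induction on the derivations of Lemma~\ref{lem:facts}, they are true at all these positions. Conversely, give the array gates their intended values and evaluate all other gates from them. This is possible because every cycle passes through an array gate. If a rule fires under this assignment, then its premises are intended facts and the rails carry their actual bits. By Lemma~\ref{lem:facts}, its conclusion is intended. The assignment is thus closed under derivation, so it contains every true triple.

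Finally, let $g^*$ be the gate saying that the first bit of $S$ is $1$, and let $a^*N+b^*=t^*$. Writing out the tables takes $2^m m^{\cO(1)}$ time. This proves Lemma~\ref{lem:pair}.

\section{Reduction from Circuit-Pair to Graph Simulation}\label{sec:sim}

\subsection{Technical Overview}

Following \cite{GHT21}, we build the pattern from the tables on $A$ and the host from the tables on $B$. Since both are now graphs, gadgets can be shared and can point to one another in cycles.

A simulation fails only for a finite reason, just as a triple is true only for a finite reason. We therefore represent truth by failure. This exchanges the roles of AND and OR, so our AND gadget is the OR gadget of \cite{GHT21}. It has two branches, each of which checks one input and sends the other to a universal gadget. Here the universal gadget is a single vertex.

\subsection{Reduction}

The pattern $P$ has a vertex $P_g(a)$ for each $g\in\Gamma$ and $a\in A$. The host $G$ has a vertex $G_g(b)$ for each $g\in\Gamma$ and $b\in B$. It also has a vertex $U$ with loops labeled $0$ and $1$, so that $u\preceq U$ for every vertex $u$ of $P$.

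\head{Invariants.}
\begin{enumerate}
\item The gadget of $P_g(a)$ does not depend on $b$, and that of $G_g(b)$ does not depend on $a$.
\item Each gadget has constantly many vertices, all of out-degree at most two.
\item $P_g(a)\preceq G_g(b)$ if and only if $(g,a,b)$ is not true.
\end{enumerate}
The first two will be evident. Because of the cycles, we record a local equivalence for each gate and prove the third invariant at the end.

\head{Input Gate.}
For a table $\alpha$, give $P_g(a)$ a $0$-loop if $\alpha(a)=1$, and give $G_g(b)$ no edges. For a table $\beta$, give $P_g(a)$ a $0$-loop, and give $G_g(b)$ a $0$-loop if $\beta(b)=0$. In both cases, $P_g(a)\preceq G_g(b)$ exactly when the table entry is $0$.

\head{AND Gate.}
For $g=g_1\land g_2$, add vertices $P'_g(a)$, $G^1_g(b)$, $G^2_g(b)$ and the edges
\[
\begin{array}{lll}
P_g(a)\xrightarrow{0}P'_g(a),& P'_g(a)\xrightarrow{0}P_{g_1}(a),& P'_g(a)\xrightarrow{1}P_{g_2}(a),\\[2pt]
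G_g(b)\xrightarrow{0}G^1_g(b),& G^1_g(b)\xrightarrow{0}G_{g_1}(b),& G^1_g(b)\xrightarrow{1}U,\\[2pt]
G_g(b)\xrightarrow{0}G^2_g(b),& G^2_g(b)\xrightarrow{0}U,& G^2_g(b)\xrightarrow{1}G_{g_2}(b).
\end{array}
\]
For $e\in\{1,2\}$, we have $P'_g(a)\preceq G^e_g(b)$ exactly when $P_{g_e}(a)\preceq G_{g_e}(b)$. Hence $P_g(a)\preceq G_g(b)$ exactly when this holds for at least one $e$.

\head{OR Gate.}
For $g=g_1\lor g_2$, give $P_g(a)$ a $0$-edge to $P_{g_1}(a)$ and a $1$-edge to $P_{g_2}(a)$. Give $G_g(b)$ the corresponding edges to $G_{g_1}(b)$ and $G_{g_2}(b)$. Then $P_g(a)\preceq G_g(b)$ exactly when $P_{g_e}(a)\preceq G_{g_e}(b)$ for both values of $e$.

\head{Link Gate.}
Add $P_g(a)\xrightarrow{0}P_{g_1}(\sigma(a))$ and $G_g(b)\xrightarrow{0}G_{g_1}(\tau(b))$. Then $P_g(a)\preceq G_g(b)$ exactly when $P_{g_1}(\sigma(a))\preceq G_{g_1}(\tau(b))$.

\subsection{Completing the Reduction}

If $(g,a,b)$ is true, then induction on its derivation and the local equivalences give $P_g(a)\not\preceq G_g(b)$. For the converse, consider the relation that consists of
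\begin{itemize}
\item the pairs $(P_g(a),G_g(b))$ for which $(g,a,b)$ is not true,
\item the pairs $(P'_g(a),G^e_g(b))$ for which $(g_e,a,b)$ is not true, and
\item all pairs $(u,U)$.
\end{itemize}
A triple that is not true has table entry $0$ at an input gate. It has at least one untrue input at an AND gate, and only untrue inputs at an OR or link gate. In each case, every pattern edge can be answered within the relation. The same holds for pairs of the second and third kinds. The relation is therefore a simulation, which proves the third invariant.

Set $u_0=P_{g^*}(a^*)$ and $v_0=G_{g^*}(b^*)$. The graphs have size $\cO(N|\Gamma|)$ and can be built in linear time. With Lemma~\ref{lem:pair}, this proves Theorem~\ref{thm:sim}.

The theorem also holds with labels on vertices. It suffices to split each vertex into two copies, one for each label of an entering edge.

\section{Reduction from Circuit-Pair to Dyck Reachability}\label{sec:dyck}

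\subsection{Technical Overview}

There is now only one graph, and a vertex can remember $a$ or $b$ but not both. We represent $(g,a,b)$ by a balanced walk that enters the gadget of $g$ at $a$ and leaves it at $b$. Brackets act as a stack, so gadgets can call one another like procedures.

The AND gate is the hard case. It must call two gadgets at the same $a$ and make sure that they return the same $b$. These two comparisons cross each other, so a stack cannot perform them directly. Instead we compute the sum of the two returned values. We choose $B$ to be one of Behrend's sets \cite{Beh46}, in which $b_1+b_2=2b$ forces $b_1=b_2=b$. The underlying triples $(a,a+b,a+2b)$ are those of the Ruzsa--Szemer\'edi construction \cite{RS78}.

\subsection{Reduction}

Let $d=\lceil\sqrt{\log N}\rceil+3$, $q=2^d$ and $X=\mathbb Z_{2q}^d$. Then $|X|=N\cdot2^{\cO(\sqrt{\log N})}$. The squared Euclidean norm takes at most $dq^2$ values on $\{0,\dots,q-1\}^d$. Some value is therefore taken at least $q^{d-2}/d\ge2^{d(d-3)}\ge N$ times. We find $N$ vectors of equal norm by enumeration, and identify both $A$ and $B$ with this subset of $X$.

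Suppose that $b_1+b_2=2b$ in $X$ for $b_1,b_2,b\in B$. All coordinates on both sides are below $2q$, so the equation also holds over the integers. Then
\begin{equation}\label{eq:beh}
\|b_1-b_2\|^2=2\|b_1\|^2+2\|b_2\|^2-4\|b\|^2=0,\qquad\text{so}\qquad b_1=b_2=b.
\end{equation}

For now we allow unlabeled edges and many bracket types. The gadget of a gate $g$ has entry vertices $\inn(g,x)$ and exit vertices $\out(g,x)$ for $x\in X$. Between them it has private layers of vertices indexed by $X$. We think of the index of the current vertex as a variable $x$.

\head{Instructions.}
There is one bracket type for each element of $\mathbb Z_{2q}$. Opening it pushes that element, and closing it pops that element. A vector is pushed in the order of coordinates $1,\dots,d$ and popped in the reverse order. We use the following instructions.
\begin{itemize}
\item \textsc{Copy} pushes $x$ and keeps $x$.
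\item \textsc{Guess} pushes an arbitrary vector $z$ and replaces $x$ by $x-z$.
\item \textsc{Add} and \textsc{Sub} pop a vector $z$ and replace $x$ by $x+z$ and $x-z$, respectively.
\item \textsc{Match} pops a vector, which must equal $x$, and keeps $x$.
\end{itemize}
Each instruction handles one coordinate per layer. For example, the layer of \textsc{Add} for coordinate $j$ has one edge for each $x\in X$ and $\zeta\in\mathbb Z_{2q}$. This edge closes bracket $\zeta$ and adds $\zeta$ to coordinate $j$ of $x$. Thus an instruction has at most $2qd|X|$ edges.

Each occurrence of a further instruction, \textsc{Call}$(g')$, has its own bracket type. For every $x$, a \emph{call edge} opens this bracket and goes from vertex $x$ of the current layer to $\inn(g',x)$. For every $x$, a \emph{return edge} closes it and goes from $\out(g',x)$ to vertex $x$ of the next layer. Only call edges enter entry vertices, and only return edges leave exit vertices.

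\head{Invariants.}
\begin{enumerate}
\item Each gadget has $\cO(qd|X|)$ vertices and edges, and at most two calls.
\item A balanced walk from $\inn(g,x)$ to $\out(g,x')$ exists if and only if $x\in A$, $x'\in B$ and $(g,x,x')$ is true.
\end{enumerate}
The first will be evident. For each gate, we check that its gadget implements its derivation rule, provided that its calls behave as in the second invariant.

\head{Input Gate.}
Add one middle vertex. For a table $\alpha$, join $\inn(g,a)$ to it if $\alpha(a)=1$, and join it to $\out(g,b)$ for all $b\in B$. For a table $\beta$, join $\inn(g,a)$ to it for all $a\in A$, and join it to $\out(g,b)$ if $\beta(b)=1$. These edges are unlabeled.

\head{AND Gate.}
The gadget of $g=g_1\land g_2$ runs the following instructions. The table shows the state after each one, for an entry at $a$.
\begin{center}
\begin{tabular}{lll}
Instruction & Value of $x$ & Stack (top at the right)\\\hline
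\textsc{Copy}, \textsc{Copy} & $a$ & $a,\ a$\\
\textsc{Call}$(g_1)$ & $b_1$ & $a,\ a$\\
\textsc{Add} & $a+b_1$ & $a$\\
\textsc{Copy} & $a+b_1$ & $a,\ a+b_1$\\
\textsc{Guess} & $a+b_1-z$ & $a,\ a+b_1,\ z$\\
\textsc{Call}$(g_2)$ & $b_2$ & $a,\ a+b_1,\ z$\\
\textsc{Match} (forces $z=b_2$) & $b_2$ & $a,\ a+b_1$\\
\textsc{Add} & $a+b_1+b_2$ & $a$\\
\textsc{Sub} & $b_1+b_2$ & empty
\end{tabular}
\end{center}
For each $b\in B$, an unlabeled edge leads from vertex $2b$ of the last layer to $\out(g,b)$.

Suppose that a walk passes through the gadget and exits at $b$. Its calls show that $b_1,b_2\in B$, and that $(g_1,a,b_1)$ and $(g_2,a+b_1-b_2,b_2)$ are true. Its last edge shows that $b_1+b_2=2b$. By \eqref{eq:beh}, the two triples are $(g_1,a,b)$ and $(g_2,a,b)$. Conversely, if these two triples are true, then choosing $b_1=z=b_2=b$ gives a balanced walk through the gadget.

\head{OR Gate.}
Use two parallel branches from the entry layer to the exit layer, joined to them by unlabeled edges that keep $x$. One branch is \textsc{Call}$(g_1)$ and the other is \textsc{Call}$(g_2)$. The gadget leads from $a$ to $b$ exactly when one of the calls does.

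\head{Link Gate.}
For each $a\in A$, an unlabeled edge leads from $\inn(g,a)$ to vertex $\sigma(a)$ of a new layer. Next comes \textsc{Call}$(g_1)$. For each $b\in B$, an unlabeled edge then leads from vertex $\tau(b)$ to $\out(g,b)$. The gadget leads from $a$ to $b$ exactly when the call leads from $\sigma(a)$ to $\tau(b)$.

\subsection{Completing the Reduction}

The `if' direction of the second invariant follows by induction on derivations. For the `only if' direction, we use induction on the length of a balanced walk from $\inn(g,x)$ to $\out(g,x')$.

Scan the walk from the start. When it takes a call edge, the matching bracket lies on a return edge of the same \textsc{Call} instruction. The part strictly between these two edges is a shorter balanced walk from an entry to an exit of the called gadget. The induction hypothesis applies to it, and we resume the scan after the return edge.

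The scan meets no other return edge, because all earlier call brackets are already closed. So the remaining edges pass once through the gadget of $g$. Their brackets are balanced, since we skipped only balanced parts. Each pop therefore receives what the matching push stored. The analysis of the gate now shows that $(g,x,x')$ is true.

Set $u_0=\inn(g^*,a^*)$ and $v_0=\out(g^*,b^*)$. To reach two bracket types, give all types binary codes of a common length $\cO(\log(q+|\Gamma|))$. Replace an opening edge by a private path that opens the bits of its code in order. Replace a closing edge by one that closes them in reverse order. Replace an unlabeled edge by a path that opens and closes one bracket. Since the codes have equal length, a walk between original vertices is balanced after this change exactly when it was balanced before.

The size of the graph and the time to build it are $|\Gamma|\log(2|\Gamma|)\cdot N\cdot2^{\cO(\sqrt{\log N})}$, with an absolute constant in the exponent. With Lemma~\ref{lem:pair}, this proves Theorem~\ref{thm:dyck}.

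\section{Discussion}\label{sec:disc}

Both reductions store a value that depends on $(a,b)$ without ever building a vertex for that pair. In Graph Simulation, the two halves lie in different graphs. In Dyck Reachability, they lie at the two ends of a walk. This is the independence of the two objects that drives the reductions in \cite{GHT21}. There, the $N^2$ evaluations do not interact, and together they amount to an exhaustive search. With link gates they can pass information to one another, and together they carry out an arbitrary computation of about $N^2$ steps. This is why diagonalization can take the place of a conjecture.

Three questions remain. Our unconditional bounds hold only for deterministic algorithms, and a randomized version would need a separation between deterministic and randomized time that we do not know. For Dyck Reachability, a gap remains between exponents two and three. Our encoding stores one gate value per pair of vertices, so it cannot close this gap. Finally, we obtain no unconditional bound for PMLG or subtree isomorphism, for which we have no gadgets that support feedback.

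\appendix
\section{Proving the implications of the lower bounds}\label{app}

A two-way pushdown automaton has a finite control, a stack, and one head that moves in both directions over a read-only input between endmarkers.

\begin{thm}[\cite{Coo71}]\label{thm:cook}
Every language recognized by a 2DPDA can be decided in linear time on a deterministic RAM with words of logarithmic size.
\end{thm}

\noindent\textbf{Corollary~\ref{cor:pda}.}
\emph{Some 2NPDA recognizes a language that has no deterministic $\cO(n^{2-\varepsilon})$ time algorithm for any $\varepsilon>0$. In particular, no 2DPDA recognizes this language.}

\begin{proof}
It is known that a 2NPDA can solve Dyck Reachability (see \cite{CMS22}). We give an encoding of near-linear length. We may assume that $u_0\ne v_0$. Name the vertices by bit strings of a common length $\cO(\log n)$, using the all-zero string for $u_0$ and the all-one string for $v_0$. For each edge $u\xrightarrow{c}v$, write $\#$, the reversed name of $u$, the bracket $c$, and the name of $v$. The resulting word has length $\cO(n\log n)$.

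The automaton keeps the unmatched brackets of a walk on its stack, with the name of the current vertex above them. It begins by pushing a nondeterministically chosen positive number of zeros. It then repeats the following steps.
\begin{enumerate}
\item Move the head to any symbol $\#$.
\item Read the reversed name and pop the same bits. Check that the top of the stack is now a bracket or the bottom marker.
\item Push the bracket of the edge if it is an opening bracket. Otherwise pop a matching opening bracket.
\item Read the second name and push it.
\end{enumerate}
A failed check rejects. After any round, the automaton may empty its stack and accept if it finds only ones above the bottom marker.

On our words, accepting computations correspond exactly to balanced walks from $u_0$ to $v_0$. An $\cO(n^{2-\varepsilon})$ algorithm for the language of this automaton would thus contradict Theorem~\ref{thm:main}. By Theorem~\ref{thm:cook}, no 2DPDA recognizes the language.
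\end{proof}

Two edge-labeled directed graphs $P,G$ pass the \emph{arc consistency test} if there are nonempty sets $D(u)\subseteq V(G)$, for $u\in V(P)$, with the following property. For every edge $u\xrightarrow{c}u'$, each element of $D(u)$ has a $c$-successor in $D(u')$, and each element of $D(u')$ has a $c$-predecessor in $D(u)$.

\bigskip
\noindent\textbf{Corollary~\ref{cor:ac}.}
\emph{No deterministic algorithm tests arc consistency in $\cO(n^2/\log^{11}n)$ time.}

\begin{proof}
Take an instance $P,G,u_0,v_0$ from Theorem~\ref{thm:sim}, and let $V=V(G)$. We use two new labels, $2$ and $3$. Add to $P$ a directed triangle $f_1,f_2,f_3$ of $3$-edges and the edge $f_1\xrightarrow{2}u_0$. Add to $G$ a vertex $Z$ with $0$-edges and $1$-edges to all of $V\cup\{Z\}$. Also add vertices $y,z$, with $3$-edges in both directions between them, the edge $y\xrightarrow{2}v_0$, and $2$-edges from $z$ to all of $V\cup\{Z\}$. The size grows by a constant factor.

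Suppose that $u_0\preceq v_0$. Put $D(f_i)=\{y,z\}$, and put $D(u)=\{v\in V:u\preceq v\}\cup\{Z\}$ for the original vertices $u$. On the original edges, the simulation and the loops at $Z$ supply successors, and $Z$ supplies predecessors. On the $2$-edge, $y$ has successor $v_0$, $z$ has successor $Z$, and $z$ supplies predecessors. On the triangle, $y$ and $z$ support each other. So the test is passed.

Conversely, suppose that the test is passed. Only $y$ and $z$ have $3$-edges, so $D(f_1)$ contains one of them. Going once around the triangle shows that it contains both. The only $2$-successor of $y$ is $v_0$, so $v_0\in D(u_0)$. Edges from $V$ stay in $V$. Hence the pairs $(u,v)$ with $u$ original and $v\in D(u)\cap V$ form a simulation, and $u_0\preceq v_0$.

The proof of Theorem~\ref{thm:main} now applies to the composed reduction.
\end{proof}

\noindent\textbf{Corollary~\ref{cor:rand}.}
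\emph{Let $0<\varepsilon<1$. If Graph Simulation or Dyck Reachability has a randomized $\cO(n^{2-\varepsilon})$ time algorithm, then every decision problem with a deterministic $\cO(n^2)$ time algorithm has a randomized $n^{2-\varepsilon+o(1)}$ time algorithm.}

\begin{proof}
The deterministic computation on an input of size $n$ is a bounded run with $m=\log n+\cO(1)$. Theorem~\ref{thm:sim} or Theorem~\ref{thm:dyck} turns it into a single instance of size $n^{1+o(1)}$ in $n^{1+o(1)}$ time. Run the randomized algorithm on that instance.
\end{proof}

\end{document}
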